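\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\Lb}{\underline L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Critical solutions of subconformal wave equations]{Large critical solutions of the defocusing wave equation below the conformal power, without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$\partial_t^2u-\Delta u+|u|^{p-1}u=0,\qquad (t,x)\in\R^{1+3},$$
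with $1+\sqrt2<p<3$. The data lie in the critical space $\dot H^{s_c}\times\dot H^{s_c-1}$ together with two angular derivatives. We prove that every such datum, of any size, gives a global solution. If $p>\frac{1+\sqrt{17}}2$, the solution scatters and obeys bounds depending only on the norm of the datum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns real-valued solutions of the defocusing wave equation on $\R\times\R^3$,
\begin{equation}\label{NLW}
\left\{\begin{aligned}
&\partial_t^2u-\Delta u+|u|^{p-1}u=0,\\
&(u,\partial_tu)(0)=(u_0,u_1).
\end{aligned}\right.
\end{equation}
The scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^{\frac2{p-1}}u(\lambda t,\lambda x)
\end{equation}
preserves the equation and the norm of
$$\cH=\dot H^{s_c}(\R^3)\times\dot H^{s_c-1}(\R^3),\qquad s_c=\frac32-\frac2{p-1}.$$
The conserved energy
$$\int\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}\Big)dx$$
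is critical for $p=5$, and the equation is conformally invariant for $p=3$. We study the subconformal range $p<3$. There $s_c<\frac12$, and energy and momentum both lie above the critical regularity.

For $p<5$, smooth or finite energy data give global solutions \cite{Jo,GV1}. Lindblad and Sogge \cite{LS} developed the local and small data theory in $\cH$ for $p\ge3$. For $p<3$ their counterexamples, which use Lorentz transformations, show that $\cH$ alone is not a suitable class. Angular regularity repairs this. For $p$ above John's exponent $1+\sqrt2$ \cite{John}, small data in $\cH$ give global solutions if they are radial \cite{Hi} or have some angular derivatives in $\cH$. The latter result is due to Fang and Wang \cite{FW} and to Hidano, Metcalfe, Smith, Sogge and Zhou \cite{HMSSZ}.

For large data, global existence below the energy space but above the critical regularity goes back to \cite{KPV,GP}. At the critical regularity, scattering was first proved under the assumption that the solution stays bounded in $\cH$. See \cite{Sh1,DL} for radial solutions and \cite{DLMM} for general solutions with $3<p<5$. Dodson \cite{D1,D2} removed this assumption for radial data and $3\le p<5$; higher dimensions are treated in \cite{D3}.

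Below the conformal power, the closest large data result is due to Yang \cite{Y}. He proved scattering in $\cH$ for $p>\frac{1+\sqrt{17}}2$, without symmetry, provided that the energy weighted by $(1+|x|)^\gamma$ is finite for some $\gamma>\frac{5-p}{p-1}$. Such data have more regularity and more decay than scaling requires. We know of no published unconditional result for large data of critical regularity when $p<3$.

We prove such a result. Let $\Delta_\omega$ be the Laplacian on $S^2$, acting on the variable $\omega=x/|x|$, and let $\cH_\Omega$ be the scale-invariant space with norm
$$\|(u_0,u_1)\|_{\cH_\Omega}=\|(1-\Delta_\omega)(u_0,u_1)\|_{\cH}.$$
We write $\vec u=(u,\partial_tu)$. Solutions are defined in Section \ref{sec:local}.

\begin{thm}\label{main}
Let $1+\sqrt2<p<3$ and $(u_0,u_1)\in\cH_\Omega$.
\begin{enumerate}
\item Equation \eqref{NLW} has a unique global solution $\vec u\in C(\R;\cH_\Omega)$. On every compact time interval it depends continuously on the data.
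\item If $p>\frac{1+\sqrt{17}}2$, there are free waves $u_\pm$ such that
$$\lim_{t\to\pm\infty}\|\vec u(t)-\vec u_\pm(t)\|_{\cH_\Omega}=0.$$
\item For $p$ as in \textup{(2)}, there is a nondecreasing function $C_p:[0,\infty)\to[0,\infty)$ such that
$$\sup_{t\in\R}\|\vec u(t)\|_{\cH_\Omega}+\Big(\int_\R\int_0^\infty\|u(t,r\,\cdot)\|_{H^2(S^2)}^p\,r^{\frac2{p-1}}\,dr\,dt\Big)^{\frac1p}\le C_p\big(\|(u_0,u_1)\|_{\cH_\Omega}\big).$$
\end{enumerate}
\end{thm}

\begin{remark}
(1) No symmetry, smallness, extra decay or a priori bound is assumed. Part (1) covers every subconformal power treated by the small data theory of \cite{FW,HMSSZ}. Parts (2) and (3) cover every subconformal power for which \cite{Y} gives scattering in $\cH$.

(2) We do not prove scattering for $1+\sqrt2<p\le\frac{1+\sqrt{17}}2$. We do not claim that two angular derivatives are necessary: this is the number used in \cite{HMSSZ}, but fewer suffice for small data \cite{FW}. The function $C_p$ is obtained by compactness and is not explicit.
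\end{remark}

\textbf{Sketch of the proof:}

In step 1, we show that a free wave $v$ with data in $\cH_\Omega$ obeys
\begin{equation}\label{dom}
|x|\,|v(t,x)|\le A(t-|x|)+A(t+|x|),\qquad A\in L^q(\R),\quad q=\frac{p-1}{3-p}.
\end{equation}
As in \cite{John}, positivity of the fundamental solution extends such a bound to Duhamel integrals.

In step 2, we write $u=v+w$, where $v$ has small data and $w$ has smooth compactly supported data. Splittings of this kind come from \cite{Ca,Bo}, and were used for waves in \cite{KPV,GP,D1,D2}. If $v$ solved \eqref{NLW}, the equation for $w$ would contain $|v|^{p-1}w$, which \eqref{dom} does not place in $L^2_{\rm loc}$ when $p<\frac52$. We therefore truncate the equation for the rough part. This device is used in \cite{BDSW} for Schr\"odinger equations, with a truncation in time. Ours is in amplitude: $v$ receives the nonlinearity only where $|v|>|w|$. Then $v$ stays small however large $w$ is, and
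$$\big|\partial_t^2w-\Delta w+|w|^{p-1}w\big|\lesssim|w|^{p-1}\min\{|w|,|v|\}.$$

In step 3, we apply the multiplier
$$(t+r)^\kappa(\partial_t+\partial_r)+\delta(t-r)^\kappa(\partial_t-\partial_r),\qquad 1\le\kappa<p-1,$$
to $rw$. It is a variant of the multipliers in \cite{Mo,DR,Y,Sh2}. The singularities in \eqref{dom} lie on light cones, and the multiplier controls the flux of potential energy through these cones. This gives an error bound that is \emph{linear} in the weighted energy of $w$, with a small constant. So this energy grows at most like $t^\eta$, with $\eta>0$ as small as we wish. The condition $p>\frac{1+\sqrt{17}}2$ is exactly what allows $\kappa$ to exceed the scaling value $2-2s_c$.

\section{Preliminary}

\subsection{Notation}
Throughout, $1+\sqrt2<p<3$, $f(u)=|u|^{p-1}u$ and $\Box=\partial_t^2-\Delta$. We put
$$s=s_c,\qquad q=\frac{p-1}{3-p},\qquad\theta=\frac{p-1}{p+1}.$$
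Then $2<p<q$, and
\begin{equation}\label{exps}
\frac1q=\frac12-s=\frac2{p-1}-1,\qquad \frac12-\frac1p<s<\theta<\frac12,\qquad 2-2s=\frac{5-p}{p-1}=\frac2\theta-3.
\end{equation}
Implicit constants depend only on $p$ and on the parameter $\kappa$ fixed in Section \ref{sec:proof}, unless stated otherwise.

We write $x=r\omega$ and $\Omega_j=(x\times\nabla)_j$, so that $\Delta_\omega=\sum_j\Omega_j^2$. These operators commute with $\Box$ and $|\nabla|$. The norm and inner product of $L^2(S^2)$ are $\|\cdot\|_\omega$ and $\langle\cdot,\cdot\rangle$. For a space $E$ of functions on $S^2$ and an interval $I$, let
$$\|u\|_{S_E(I)}^p=\int_I\int_0^\infty\|u(t,r\,\cdot)\|_E^p\,r^{\frac2{p-1}}dr\,dt,\qquad
\|G\|_{N_E(I)}=\int_I\int_0^\infty\|G(t,r\,\cdot)\|_E\,r^{\frac2{p-1}}dr\,dt.$$
For $E=L^2,L^\infty,H^2$ we use the subscripts $2,\infty,\Omega$. The $S$ norms are invariant under \eqref{scaling}. Since $H^2(S^2)\subset L^\infty(S^2)$, the $\Omega$ norms control the $\infty$ norms. We also set
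$$Y=L^{\frac2s}_tL^{\frac2{1-s}}_x,\qquad Z=L^{\frac2{1+s}}_tL^{\frac2{2-s}}_x,\qquad
\cD_\tau G(t)=\int_\tau^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}G(t')\,dt'.$$

The projection onto spherical harmonics of degree at most $\ell$ is a weighted average of rotations. So it preserves $C_c^\infty$, and it maps $\cH$ boundedly into $\cH_\Omega$. Hence $C_c^\infty\times C_c^\infty$ is dense in $\cH_\Omega$.

\subsection{Some basic lemmas}
Let $\cM$ be the Hardy--Littlewood maximal operator on $\R$. Let $\cM_j$ be the same operator applied, as a function of the angle, along the orbits of the rotations generated by $\Omega_j$. It is bounded on $L^m(S^2)$ and on $L^m(\R^3)$ for $1<m\le\infty$. The first lemma is a known pointwise interpolation inequality, see \cite{MS}.

\begin{lem}\label{lem:GN}
If $g\in H^2(S^2)$, then $|\Omega_jg|^2\lesssim\cM_jg\cdot\cM_j(\Omega_j^2g)$ almost everywhere.
\end{lem}
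\begin{proof}
On almost every orbit, $g$ is a periodic function in $H^2_{\rm loc}(\R)$. Compare $g'(y)$ with a smooth average of $g'$ over $[y-h,y+h]$, and integrate by parts in the average. This gives $|g'(y)|\lesssim h^{-1}\cM g(y)+h\cM g''(y)$ for every $h>0$. Now optimize in $h$.
\end{proof}

The second lemma describes our truncation. For $u,w\in\R$, let $\Pi(u,w)$ be the median of the three numbers $0,u,2w$.

\begin{lem}\label{lem:Pi}
The function $\Pi$ is Lipschitz, and $|\Pi(u,w)|\le\min\{|u|,2|w|\}$. With $v=u-w$,
$$|f(u)-f(\Pi(u,w))|\lesssim|v|^p,\qquad|f(\Pi(u,w))-f(w)|\lesssim|w|^{p-1}\min\{|w|,|v|\}.$$
\end{lem}
\begin{proof}
The number $\Pi(u,w)$ is the point nearest to $u$ in the segment from $0$ to $2w$. This gives the first assertions. If $|v|\le|w|$ then $\Pi(u,w)=u$. Otherwise $|\Pi(u,w)|\le|u|\le2|v|$. This proves the first estimate. The second follows from $|\Pi(u,w)-w|\le\min\{|w|,|v|\}$.
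\end{proof}

\subsection{Linear wave operator}
We use two known estimates. The first is the Strichartz estimate \cite{GV2,LS}
\begin{equation}\label{Str}
\|e^{it|\nabla|}h\|_{L^{2/\gamma}_tL^{2/(1-\gamma)}_x(\R^{1+3})}\lesssim_\gamma\|h\|_{\dot H^\gamma},\qquad0<\gamma<1.
\end{equation}
The second is the weighted estimate of \cite{FW,HMSSZ}. For $2\le m\le\infty$ and $\frac12-\frac1m<\gamma<\frac32-\frac1m$,
\begin{equation}\label{WStr}
\Big\|r^{\frac32-\gamma-\frac4m}\big\|e^{it|\nabla|}h(r\,\cdot)\big\|_\omega\Big\|_{L^m(r^2dr\,dt)}\lesssim_{m,\gamma}\|h\|_{\dot H^\gamma}.
\end{equation}

\begin{lem}\label{lem:lin}
Let $\Box u=G=G_1+G_2$ on $I$, and let $t_0\in I$. Then
\begin{align}
\|\vec u\|_{C(I;\cH)}+\|u\|_{S_2(I)}+\|u\|_{Y(I)}&\lesssim\|\vec u(t_0)\|_\cH+\|G_1\|_{N_2(I)}+\|G_2\|_{Z(I)},\label{lin1}\\
\|\vec u\|_{C(I;\cH_\Omega)}+\|u\|_{S_\Omega(I)}&\lesssim\|\vec u(t_0)\|_{\cH_\Omega}+\|G\|_{N_\Omega(I)}.\label{lin2}
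\end{align}
\end{lem}
\begin{proof}
For free waves use \eqref{Str} and \eqref{WStr} with $\gamma=s$ and $m=p$; this is allowed by \eqref{exps}. The dual of \eqref{WStr} with $\gamma=1-s$ and $m=\infty$ gives $N_2\subset L^1_t\dot H^{s-1}$, which handles $G_1$. For $G_2$ use the dual of \eqref{Str} with $\gamma=1-s$ and the Christ--Kiselev lemma \cite{CK}. The lemma applies because $\frac2{1+s}<2<\min\{p,\frac2s\}$. Applying \eqref{lin1} to $(1-\Delta_\omega)u$ gives \eqref{lin2}.
\end{proof}

\section{Linear flow estimates for angularly regular data}

We call $v$ \emph{$\eps$-dominated} on $I$ if \eqref{dom} holds almost everywhere on $I\times\R^3$ for some $A\ge0$ with $\|A\|_{L^q(\R)}\le\eps$. By \eqref{exps}, this notion is invariant under \eqref{scaling}. The main estimate of this section is the following.

\begin{prop}\label{prop:dom}
Let $\Box v=G$ on an interval $I$ with left endpoint $t_0\in I$, and put
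$$K=\|\vec v(t_0)\|_{\cH_\Omega}+\|G\|_{N_\infty(I)}.$$
Then $\|v\|_{S_\infty(I)}\lesssim K$, and $v$ is $CK$-dominated on $I$.
\end{prop}

The proof rests on the plane wave representation. Let $z$ be a free wave, and put $h_\pm=\frac12(\hat z(0)\pm(i|\xi|)^{-1}\widehat{\partial_tz}(0))$. In the Fourier representation of $z$, write $\xi=\tau\omega$, with $\tau>0$ in the term containing $h_+$ and $\tau<0$ in the term containing $h_-$. This gives
\begin{equation}\label{plane}
z(t,x)=\int_{S^2}\partial_yF(t+x\cdot\omega,\omega)\,d\omega,
\end{equation}
where the Fourier transform of $F(y,\omega)$ in $y$ is a constant multiple of $\tau h_{\operatorname{sgn}\tau}(\tau\omega)$. By the Sobolev and Plancherel inequalities,
\begin{equation}\label{Fnorm}
\|F\|_{L^q(\R;H^2(S^2))}\lesssim\|F\|_{\dot H^s(\R;H^2(S^2))}\sim\|\vec z(0)\|_{\cH_\Omega}.
\end{equation}

\begin{lem}\label{lem:plane}
Let $c\in H^2(S^2)$ and $h(y)=\|F(y)-c\|_{H^2(S^2)}$. Then for almost every $(t,r)$,
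$$r\|z(t,r\,\cdot)\|_{L^\infty(S^2)}\lesssim h(t+r)+h(t-r)+\int_{-1}^1\frac{h(t+r\mu)}{\sqrt{1-\mu^2}}\,d\mu.$$
\end{lem}
\begin{proof}
Only $\partial_yF$ enters \eqref{plane}, so we may replace $F$ by $F-c$. By density we may take it smooth. Fix $\omega_0$, and let $\bar F(y,\mu)$ be the integral of $F(y,\cdot)$ with respect to the azimuth over the circle $\{\omega\cdot\omega_0=\mu\}$. Then
$$rz(t,r\omega_0)=r\int_{-1}^1(\partial_y\bar F)(t+r\mu,\mu)\,d\mu
=\bar F(t+r,1)-\bar F(t-r,-1)-\int_{-1}^1(\partial_\mu\bar F)(t+r\mu,\mu)\,d\mu.$$
The boundary terms are controlled by $H^2(S^2)\subset L^\infty(S^2)$. By the divergence theorem, $(1-\mu^2)\partial_\mu\bar F$ equals, up to sign, the integral of $\Delta_\omega F$ over the smaller cap bounded by the circle. That cap has area $2\pi(1-|\mu|)$. So Cauchy--Schwarz gives $|\partial_\mu\bar F(y,\mu)|\lesssim(1-\mu^2)^{-1/2}h(y)$.
\end{proof}

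\begin{proof}[Proof of Proposition \ref{prop:dom}]
Write $v=z+\cD_{t_0}G$. The $S_\infty$ bound for $z$ follows from \eqref{lin2}. Apply Lemma \ref{lem:plane} with $c=0$, and decompose the integral dyadically in the distance from $\mu$ to $\pm1$. This yields $r|z|\lesssim\cM h(t+r)+\cM h(t-r)$. By \eqref{Fnorm}, $\|\cM h\|_{L^q}\lesssim K$.

Now let $G^*(t,r)=\|G(t,r\,\cdot)\|_{L^\infty(S^2)}$. The fundamental solution is nonnegative, so $|\cD_{t_0}G|\le\cD_{t_0}G^*$. The majorant is radial, so its $S_\infty$ norm is $O(K)$ by \eqref{lin1}. Moreover,
$$r\,\cD_{t_0}G^*(t,r)=\frac12\int_{t_0}^t\int_{|t-r-t'|}^{t+r-t'}r'G^*(t',r')\,dr'dt'\le A(t-r),$$
where
$$A(y)=\int_I\int_0^\infty1_{\{|y-t'|\le r'\}}\,r'G^*(t',r')\,dr'dt'.$$
By Minkowski's inequality and $1+\frac1q=\frac2{p-1}$, we have $\|A\|_{L^q}\lesssim\|G\|_{N_\infty}$.
\end{proof}

The remaining lemma is used only for Theorem \ref{main}(3). Let $\mathcal G$ be the group generated by time translations and \eqref{scaling}. It acts unitarily on the Hilbert space of free waves with norm $\|z\|=\|\vec z(0)\|_{\cH_\Omega}$. For a bounded sequence $(z_n)$, let $\nu(z_n)$ be the supremum of $\|\zeta\|$ over all weak limits $\zeta$ of subsequences of sequences $g_n^{-1}z_n$ with $g_n\in\mathcal G$.

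\begin{lem}\label{lem:inverse}
If $\limsup_n\|z_n\|\le M$, then $\limsup_n\|z_n\|_{S_\infty(\R)}^p\lesssim M^2\nu(z_n)^{p-2}$.
\end{lem}
\begin{proof}
Tile the half-plane $\{(t,r):r>0\}$ by the squares $Q_{j,R}=[jR,(j+1)R]\times[R,2R]$, with $j\in\mathbb Z$ and $R\in2^{\mathbb Z}$. They are images of $Q=Q_{0,1}$ under $\mathcal G$. Let $J=[-2,3]$ and $\beta=\frac12-\frac1p<s$. Apply Lemma \ref{lem:plane} with $c$ the mean of $F$ over $J$, and then the Sobolev--Poincar\'e inequality:
$$\|z\|_{S_\infty(Q)}^2\lesssim\|F-c\|_{L^p(J;H^2)}^2\lesssim\iint_{J^2}\frac{\|F(y)-F(y')\|_{H^2}^2}{|y-y'|^{1+2\beta}}\,dy\,dy'.$$
For $Q_{j,R}$ the same bound holds with $J$ replaced by $R(j+J)$ and an extra factor $R^{2\beta-2s}$. Given $y,y'$ and $R$, at most six of these intervals contain both points, and none does if $5R<|y-y'|$. Summing and using \eqref{Fnorm}, we get $\sum_{j,R}\|z\|^2_{S_\infty(Q_{j,R})}\lesssim\|z\|^2$. Hence
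$$\|z\|_{S_\infty(\R)}^p\lesssim\|z\|^2\sup_{g\in\mathcal G}\|g^{-1}z\|_{S_\infty(Q)}^{p-2}.$$

It remains to see that $\zeta_n\rightharpoonup0$ implies $\|\zeta_n\|_{S_\infty(Q)}\to0$. By Rellich's theorem, $\zeta_n\to0$ in $L^2(Q;L^2(S^2))$. The sequence is bounded in $L^2(Q;H^2(S^2))$, so it tends to zero in $L^2(Q;L^\infty(S^2))$. It is also bounded in $L^q(Q;L^\infty(S^2))$, by Proposition \ref{prop:dom}. Since $2<p<q$, the claim follows.
\end{proof}

\section{Nonlinear flow estimates}

\subsection{Local theory}\label{sec:local}
A \emph{solution} on an interval $I$ is a function $u$ with $\vec u\in C(I;\cH_\Omega)$ that belongs to $S_\Omega(J)$ for every compact $J\subset I$ and satisfies Duhamel's formula. The next lemma is essentially contained in \cite{FW,HMSSZ}.

\begin{lem}\label{lem:local}
Let $z$ be a free wave with data in $\cH_\Omega$, and let $\tau\in[-\infty,\infty]$. The equation $u=z-\cD_\tau f(u)$ has a unique solution near $\tau$, which extends to a maximal interval $(T_-,T_+)$. Moreover:
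\begin{enumerate}
\item If $\|z\|$ is small, then $u$ is global and $\|u\|_{S_\Omega(\R)}\lesssim\|z\|$.
\item If $\|u\|_{S_\Omega([t_0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters forward in $\cH_\Omega$.
\item On compact subintervals of $(T_-,T_+)$, the solution depends continuously on its Cauchy data.
\end{enumerate}
\end{lem}
\begin{proof}
We have $H^2(S^2)\subset L^\infty\cap W^{1,4}$, and $f''$ is H\"older continuous of order $p-2$. So, with $M=\|u\|_{H^2}+\|\tilde u\|_{H^2}$ and $E=L^2$ or $L^\infty$, the following estimates hold on $S^2$:
\begin{gather*}
\|f(u)\|_{H^2}\lesssim\|u\|_{H^2}^p,\qquad\|f(u)-f(\tilde u)\|_E\lesssim M^{p-1}\|u-\tilde u\|_E,\\
\|f(u)-f(\tilde u)\|_{H^2}\lesssim M^{p-1}\|u-\tilde u\|_{H^2}+M^2\|u-\tilde u\|_{L^\infty}^{p-2}.
\end{gather*}
Suppose that $\|z\|_{S_\Omega(I)}$ is small, where $\tau$ lies in the closure of $I$. By Lemma \ref{lem:lin}, the Duhamel map is a contraction on the ball of radius $2\|z\|_{S_\Omega(I)}$ in $S_\Omega(I)$, which is complete in the metric of $S_2(I)$. This gives existence and (1). The same Lipschitz bound on short intervals gives uniqueness.

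Under the hypothesis of (2), $f(u)\in N_\Omega([t_0,T_+))$. By \eqref{lin2}, $\vec u$ has a limit at $T_+$ if $T_+$ is finite, which contradicts maximality. If $T_+=\infty$, the same estimate gives scattering.

For (3), cover the compact interval by finitely many intervals on which $u$ is small in $S_\Omega$. On each of them, Proposition \ref{prop:dom} gives Lipschitz dependence in $S_\infty$. The last displayed estimate and \eqref{lin2} then give continuity in $S_\Omega$ and in $C_t\cH_\Omega$.
\end{proof}

The following lemma reduces the control of $u$ to two norms that contain no derivatives.

\begin{lem}\label{lem:pers}
Let $u$ be a solution on a compact interval $I=[t_0,T]$. Suppose that for some function $w$,
$$\|u-w\|_{S_\infty(I)}+\|w\|_{L^{2(p-1)}(I\times\R^3)}\le K.$$
Then
$$\|\vec u\|_{C(I;\cH_\Omega)}+\|u\|_{S_\Omega(I)}\le C(K)\|\vec u(t_0)\|_{\cH_\Omega},$$
where $C(K)$ does not depend on $I$.
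\end{lem}
\begin{proof}
Let $V(t,r)=\|(u-w)(t,r\,\cdot)\|_{L^\infty(S^2)}$, and let $\phi$ be $u$ or $\Omega_j^2u$. We have
$$\Omega_j^2f(u)=f'(u)\Omega_j^2u+f''(u)(\Omega_ju)^2.$$
So in both cases Lemma \ref{lem:GN} gives
$$|\Box\phi|\lesssim(\cM_ju)^{p-1}\cM_j\phi\lesssim\big(V^{p-1}+(\cM_jw)^{p-1}\big)\cM_j\phi.$$
Split $\Box\phi=G_1+G_2$ accordingly. On any subinterval, H\"older's inequality gives
$$\|G_1\|_{N_2}\lesssim\|u-w\|_{S_\infty}^{p-1}\|\phi\|_{S_2},\qquad\|G_2\|_Z\lesssim\|w\|_{L^{2(p-1)}_{t,x}}^{p-1}\|\phi\|_Y.$$
Both norms of $\phi$ are finite by \eqref{lin1}, since $\Box\phi\in N_2(I)$. Divide $I$ into a number of intervals depending only on $K$, on each of which the two coefficients are small. On each interval apply \eqref{lin1} and absorb the right side. Summing over the four choices of $\phi$ gives the result.
\end{proof}

\subsection{The splitting and the estimates on $v$}

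\begin{prop}\label{prop:split}
Let $\eps>0$ be sufficiently small, and let $u$ be a solution on $I=[t_0,T]$, with $t_0>1$. Suppose that $\vec w_0\in C_c^\infty\times C_c^\infty$ is supported in $\{|x|\le t_0-1\}$, and that $\|\vec u(t_0)-\vec w_0\|_{\cH_\Omega}\le\eps$. Then there are functions $w$ and $v$ such that:
\begin{enumerate}
\item $\vec w\in C(I;H^2\times H^1)$, $\vec w(t_0)=\vec w_0$, and $w(t)$ is supported in $\{|x|\le t-1\}$;
\item $\|u-w\|_{S_\infty(I)}\lesssim\eps$, and $v$ is $C\eps$-dominated on $I$;
\item $|\Box w+f(w)|\lesssim|w|^{p-1}\min\{|w|,|v|\}$.
\end{enumerate}
The constants do not depend on $u$, $\vec w_0$ or $I$.
\end{prop}
\begin{proof}
We first replace $u$ by a smooth approximate solution. Approximate $\vec u(t_0)$ in $\cH_\Omega$, and $-f(u)$ in $N_\Omega(I)$, by smooth compactly supported functions. Let $\tilde u$ solve the linear wave equation with these data and this source. It is smooth and compactly supported in $I\times\R^3$. By \eqref{lin2} we can arrange that
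\begin{equation}\label{approx}
\|\vec{\tilde u}(t_0)-\vec u(t_0)\|_{\cH_\Omega}+\|\tilde u-u\|_{S_\infty(I)}+\|\Box\tilde u+f(\tilde u)\|_{N_\infty(I)}\le\eps.
\end{equation}

Define $w$ and $v$ by
$$\Box w+f(\Pi(\tilde u,w))=0,\qquad\vec w(t_0)=\vec w_0,\qquad v=\tilde u-w.$$
Since $\tilde u$ is bounded, the nonlinearity is globally Lipschitz in $(\tilde u,w)$, and it vanishes when $w=0$. So Picard iteration in $C(I;H^1\times L^2)$ gives a solution on all of $I$. Every iterate is supported in $\{|x|\le t-1\}$. The Lipschitz property also gives $\Box w\in L^\infty(I;H^1)$. This proves (1). Part (3) follows from Lemma \ref{lem:Pi}.

The same lemma gives
$$|\Box v|\le|\Box\tilde u+f(\tilde u)|+C|v|^p.$$
The function $v$ is bounded and compactly supported, so $\sigma(t)=\|v\|_{S_\infty([t_0,t])}$ is continuous, with $\sigma(t_0)=0$. By Proposition \ref{prop:dom} and \eqref{approx},
$$\sigma(t)\lesssim\eps+\sigma(t)^p.$$
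Hence $\sigma(T)\lesssim\eps$ and $\|\Box v\|_{N_\infty(I)}\lesssim\eps$. Proposition \ref{prop:dom} and \eqref{approx} now give (2).
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Nonlinear estimates on $w$}
Fix $\kappa\in[1,p-1)$, and put $\delta=\frac{p-1-\kappa}{2(\kappa+2)}\in(0,\frac16)$. We write
$$a=t-r,\qquad b=t+r,\qquad L=\partial_t+\partial_r,\qquad\Lb=\partial_t-\partial_r.$$
Then $Lb=\Lb a=2$ and $La=\Lb b=0$. Let $w$ be supported in $\{r\le t\}$, and put $\psi=rw$. Define the following functions of $(t,r)$:
\begin{gather*}
\cV_1=\frac1{(p+1)r^{p-1}}\int_{S^2}|\psi|^{p+1}d\omega,\qquad\cV_2=\frac1{2r^2}\int_{S^2}|\nabla_\omega\psi|^2d\omega,\qquad\cV=\cV_1+\cV_2,\\
\mathcal A=\frac12b^\kappa\|L\psi\|_\omega^2+\delta a^\kappa\cV,\qquad\mathcal B=\frac\delta2a^\kappa\|\Lb\psi\|_\omega^2+b^\kappa\cV.
\end{gather*}
The weighted energy of $w$ is
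$$\cE(t)=\int_0^\infty(\mathcal A+\mathcal B)(t,r)\,dr.$$
Since $b\ge t$, we have
\begin{equation}\label{pot}
\int_{\R^3}|w(t)|^{p+1}dx\lesssim t^{-\kappa}\cE(t).
\end{equation}

The main estimate of the paper is the following almost monotonicity. It has no restriction on the size of $\cE$.

\begin{prop}\label{prop:key}
Let $I=[T_0,T_1]$, with $0<T_0<T_1\le2T_0$. Suppose that $\vec w\in C(I;H^2\times H^1)$ is supported in $\{r\le t\}$, and that
\begin{equation}\label{hyp}
|\Box w+f(w)|\lesssim|w|^{p-1}\min\{|w|,|v|\},
\end{equation}
where $v$ is $\eps$-dominated on $I$. If $\eps$ is sufficiently small, then
$$\sup_{t\in I}\cE(t)\le(1+C\eps^{\frac12})\,\cE(T_0).$$
\end{prop}

The scaling \eqref{scaling} preserves the hypotheses and multiplies $\cE$ by a constant. So we assume that $T_0=1$. On the support of $\psi$ we then have $0\le a\le2$ and $1\le b\le4$. Double integrals below are taken over $I\times(0,\infty)$ with respect to $dr\,dt$. Put
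$$e=r(\Box w+f(w)),\qquad\mathcal J=b^\kappa\|L\psi\|_\omega+a^\kappa\|\Lb\psi\|_\omega,$$
and
$$\cR=\iint\mathcal J\,\|e\|_\omega,\qquad\Lambda=\cE(1)+\cR.$$
These numbers are finite, because $w$ is bounded and has finite energy. We first bound the energy and its fluxes by $\Lambda$.

\begin{lem}\label{lem:flux}
We have $\sup_I\cE\le\Lambda$. For almost all $a_0\ge0$ and $b_0$, and for all $R>0$,
\begin{gather}
\int_{\{t-r=a_0\}}\big(\|L\psi\|_\omega^2+a_0^\kappa\cV\big)\,dt+\int_{\{t+r=b_0\}}\cV\,dt\lesssim\Lambda,\label{flux}\\
\iint_{r\le R}\big(\|L\psi\|_\omega^2+a^\kappa\|\Lb\psi\|_\omega^2+\cV\big)\lesssim R\Lambda.\label{LED}
\end{gather}
\end{lem}
\begin{proof}
The function $\psi$ is locally in $H^2$ on $\{r>0\}$, and
$$L\Lb\psi-r^{-2}\Delta_\omega\psi+r^{1-p}f(\psi)=e.$$
Let $\mathcal W=(p-1)\cV_1+2\cV_2$, so that $(p-1)\cV\le\mathcal W\le2\cV$. Pair the equation on $S^2$ with $b^\kappa L\psi$ and with $a^\kappa\Lb\psi$. This gives
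\begin{align}
\Lb\Big(\frac12b^\kappa\|L\psi\|_\omega^2\Big)+L(b^\kappa\cV)&=2\kappa b^{\kappa-1}\cV-\frac{b^\kappa}r\mathcal W+b^\kappa\langle e,L\psi\rangle,\label{id1}\\
L\Big(\frac12a^\kappa\|\Lb\psi\|_\omega^2\Big)+\Lb(a^\kappa\cV)&=2\kappa a^{\kappa-1}\cV+\frac{a^\kappa}r\mathcal W+a^\kappa\langle e,\Lb\psi\rangle.\label{id2}
\end{align}
On the support of $\psi$ we have $b\ge2r$ and $0\le a\le b$. Add $\delta$ times \eqref{id2} to \eqref{id1}. The terms containing $\cV$ and $\mathcal W$ on the right are at most
$$\big(\kappa-(p-1)+\delta(\kappa+2)\big)\frac{b^\kappa\cV}r=-c\,\frac{b^\kappa\cV}r,\qquad c=\frac{p-1-\kappa}2>0.$$
Therefore
\begin{equation}\label{div}
\Lb\mathcal A+L\mathcal B+c\,\frac{b^\kappa\cV}r\le\mathcal J\|e\|_\omega.
\end{equation}

Multiply \eqref{div} by a Lipschitz function $\zeta(t,r)$ with $0\le\zeta\le1$, and integrate over $[1,t]\times[\rho,\infty)$. The boundary term at $r=\rho$ adds $\int\zeta(\mathcal B-\mathcal A)(t',\rho)\,dt'$ to the right side. Since $\Lb\psi=2\partial_t\psi-L\psi$ and $\delta\le\frac12$,
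$$\mathcal B-\mathcal A\le C\big(\|\partial_t\psi\|_\omega^2+\cV\big).$$
By Hardy's inequality and $\vec w\in C(I;H^2\times H^1)$,
$$\iint\frac{\|\partial_t\psi\|_\omega^2+\cV}r\lesssim\int_I\int_{\R^3}\frac{|\nabla_{t,x}w|^2+|w|^{p+1}}{|x|}\,dx\,dt<\infty.$$
So the positive part of the boundary term tends to zero along a sequence $\rho\to0$.

Taking $\zeta=1$, we obtain
\begin{equation}\label{Mor}
\sup_I\cE\le\Lambda,\qquad\iint\frac\cV r\lesssim\Lambda.
\end{equation}
Next let $g\ge0$ be bounded with $\int g=1$. Taking $\zeta=\int_a^\infty g$ and $\zeta=\int_b^\infty g$, we obtain
$$2\iint g(a)\mathcal A\le\Lambda,\qquad2\iint g(b)\mathcal B\le\Lambda.$$
Since $g$ is arbitrary, \eqref{flux} follows.

Finally, each of \eqref{id1} and \eqref{id2} has the form $\partial_tP+\partial_rQ=\Sigma$. By \eqref{Mor}, $\sup_t\int|P|\,dr+\iint|\Sigma|\lesssim\Lambda$. The two fluxes are
$$Q=b^\kappa\Big(\cV-\frac12\|L\psi\|_\omega^2\Big)\qquad\text{and}\qquad Q=a^\kappa\Big(\frac12\|\Lb\psi\|_\omega^2-\cV\Big).$$
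Multiplying by $\min\{r/R,1\}$ and integrating gives $|\iint_{r\le R}Q|\lesssim R\Lambda$. Also $\iint_{r\le R}\cV\lesssim R\Lambda$, by \eqref{Mor}. This proves \eqref{LED}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We will show that
\begin{equation}\label{goal}
\cR\lesssim\eps^{\frac12}\Lambda.
\end{equation}
Since $\Lambda=\cE(1)+\cR$, this gives $\Lambda\le(1+C\eps^{1/2})\cE(1)$, and Lemma \ref{lem:flux} completes the proof. We may assume that $\Lambda>0$. By \eqref{hyp},
\begin{equation}\label{ebound}
|e|\lesssim r^{1-p}|\psi|^{p-1}\min\{|\psi|,A(a)+A(b)\},\qquad\|A\|_{L^q}\le\eps.
\end{equation}

\textbf{Estimates for $r\ge\frac12$.}
Use $\min\{\alpha,\beta\}\le\alpha^{\frac{3-p}2}\beta^{\frac{p-1}2}$ in \eqref{ebound}, and put $H=A^{\frac{p-1}2}$. Then
$$\|e\|_\omega\lesssim\cV^{\frac12}\big(H(a)+H(b)\big),\qquad\|H\|_{L^2([0,4])}\lesssim\eps^{\frac{p-1}2}.$$
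The second bound holds because $p-1<q$. By Cauchy--Schwarz,
\begin{align*}
\iint\mathcal J\,\cV^{\frac12}H(b)&\le\Big(\iint\mathcal J^2\Big)^{\frac12}\Big(\iint H(b)^2\cV\Big)^{\frac12},\\
\iint a^\kappa\|\Lb\psi\|_\omega\cV^{\frac12}H(a)&\le\Big(\iint a^\kappa\|\Lb\psi\|_\omega^2\Big)^{\frac12}\Big(\iint H(a)^2a^\kappa\cV\Big)^{\frac12},\\
\iint\|L\psi\|_\omega\cV^{\frac12}H(a)&\le\Big(\iint\cV\Big)^{\frac12}\Big(\iint H(a)^2\|L\psi\|_\omega^2\Big)^{\frac12}.
\end{align*}
In each line the first factor is $O(\Lambda^{1/2})$, by the energy bound. The second is $O(\Lambda^{1/2}\|H\|_{L^2([0,4])})$, by \eqref{flux}. So this region contributes $O(\eps^{\frac{p-1}2}\Lambda)$ to $\cR$.

\textbf{Estimates for $r\le\frac12$.}
Here $a\ge\frac12$. For dyadic $R\le\frac14$, let $\Gamma_R=I\times[R,2R]$, and let $\cR_R$ be the contribution of $\Gamma_R$ to $\cR$. By \eqref{LED},
\begin{equation}\label{RR}
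\cR_R\lesssim(R\Lambda)^{\frac12}\Big(\iint_{\Gamma_R}\|e\|_\omega^2\Big)^{\frac12}.
\end{equation}
We bound this in two ways, in terms of $X_R=\Lambda R^{2-2s}$.

\emph{First bound.} Since $2(p-1)<p+1$, H\"older's inequality on $S^2$ gives
$$\big\||\psi|^{p-1}\big\|_\omega\lesssim(r^{p-1}\cV)^\theta.$$
Also $(p-1)(1-\theta)=2\theta$. So on $\Gamma_R$, \eqref{ebound} implies
$$\|e\|_\omega\lesssim R^{-2\theta}\cV^\theta\big(A(a)+A(b)\big).$$
Let $\Phi(a_0)$ be the integral of $\cV\,dt$ over the segment $\Gamma_R\cap\{t-r=a_0\}$. By \eqref{flux} and \eqref{LED},
$$\|\Phi\|_{L^\infty}\lesssim\Lambda,\qquad\|\Phi\|_{L^1}\lesssim R\Lambda.$$
Since $\theta>s$, interpolation gives $\|\Phi\|_{L^{\theta/s}}\lesssim\Lambda R^{s/\theta}$. On each segment $t$ ranges over an interval of length at most $R$. Using $2\theta<1$ and $\frac2q+2s=1$, we get
$$\iint_{\Gamma_R}A(a)^2\cV^{2\theta}\le R^{1-2\theta}\int A^2\Phi^{2\theta}\,da\le R^{1-2\theta}\|A\|_{L^q}^2\|\Phi\|_{L^{\theta/s}}^{2\theta}\lesssim\eps^2\Lambda^{2\theta}R^{1-2\theta+2s}.$$
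The term with $A(b)$ is treated in the same way, using the segments $t+r=b_0$. By \eqref{exps} we have $\theta(5-2s)=2$, that is, $1+s-3\theta=(2-2s)(\theta-\frac12)$. So \eqref{RR} gives
\begin{equation}\label{B1}
\cR_R\lesssim\eps\,\Lambda^{\frac12+\theta}R^{1+s-3\theta}=\eps\,\Lambda X_R^{\theta-\frac12}.
\end{equation}

\emph{Second bound.} Let $m(t)=\int_0^{2R}(\|\partial_r\psi\|_\omega^2+\cV)\,dr$. By Lemma \ref{lem:flux}, $m\lesssim\Lambda$ and $\int_Im\,dt\lesssim R\Lambda$. Since $\psi$ vanishes at $r=0$, the Sobolev and Hardy inequalities give
$$\|w(t)\|_{L^6(|x|\le2R)}^2\lesssim\int_{|x|\le2R}\Big(|\nabla w|^2+\frac{|w|^2}{|x|^2}\Big)dx\lesssim m(t).$$
Now use $|e|\lesssim r|w|^p$ and $2p<6$:
$$\iint_{\Gamma_R}\|e\|_\omega^2\lesssim\int_I\int_{|x|\le2R}|w|^{2p}\,dx\,dt\lesssim R^{3-p}\int_Im^p\,dt\lesssim R^{4-p}\Lambda^p.$$
By \eqref{RR} and \eqref{exps},
\begin{equation}\label{B2}
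\cR_R\lesssim\Lambda^{\frac{p+1}2}R^{\frac{5-p}2}=\Lambda X_R^{\frac{p-1}2}.
\end{equation}

The numbers $X_R$ form a geometric progression, and $\theta<\frac12$ because $p<3$. Use \eqref{B1} when $X_R\ge\eps$ and \eqref{B2} when $X_R<\eps$. Both series converge geometrically, and
$$\sum_R\cR_R\lesssim\big(\eps^{\frac12+\theta}+\eps^{\frac{p-1}2}\big)\Lambda.$$
Together with the estimate for $r\ge\frac12$, this proves \eqref{goal}.
\end{proof}

\subsection{Global existence and scattering}
We prove parts (1) and (2). By time reversal it suffices to consider forward times.

Fix $\kappa\in[1,p-1)$ and $\eta>0$. Choose $\eps$ so small that Proposition \ref{prop:split} applies, and that for the functions it provides the factor in Proposition \ref{prop:key} is at most $2^\eta$. Choose $\vec w_0\in C_c^\infty\times C_c^\infty$ within distance $\eps$ of $(u_0,u_1)$ in $\cH_\Omega$. Take $t_0>1$ so that $\vec w_0$ is supported in $\{|x|\le t_0-1\}$, and translate time so that the data are given at $t_0$.

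Let $T<T_+$, and let $v,w$ be given by Proposition \ref{prop:split} on $[t_0,T]$. Applying Proposition \ref{prop:key} on successive dyadic intervals, we find
$$\cE(t)\le(2t/t_0)^\eta\,\cE(t_0),\qquad t_0\le t\le T.$$
The number $\cE(t_0)$ depends only on $\vec w_0$ and $t_0$. Since $w(t)$ is supported in $\{|x|\le t\}$, H\"older's inequality and \eqref{pot} give
\begin{equation}\label{final}
\int_{\R^3}|w(t)|^{2(p-1)}dx\lesssim t^{3(1-2\theta)}\big(t^{-\kappa}\cE(t)\big)^{2\theta}\le C_0\,t^{-1-2\theta\left(\kappa-\eta-\frac{5-p}{p-1}\right)}.
\end{equation}
Here we used \eqref{exps}. The constant $C_0$ does not depend on $T$.

Suppose that $T_+<\infty$. Then \eqref{final} bounds $\|w\|_{L^{2(p-1)}([t_0,T]\times\R^3)}$ uniformly in $T<T_+$. Also $\|u-w\|_{S_\infty([t_0,T])}\lesssim\eps$. By Lemma \ref{lem:pers}, $u\in S_\Omega([t_0,T_+))$, which contradicts Lemma \ref{lem:local}. This proves (1).

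Now let $p>\frac{1+\sqrt{17}}2$. This is equivalent to $p-1>\frac{5-p}{p-1}$. So we can choose $\kappa\in[1,p-1)$ and $\eta>0$ with
$$\kappa-\eta>\frac{5-p}{p-1}.$$
The right side of \eqref{final} is then integrable on $[t_0,\infty)$. By Lemma \ref{lem:pers}, $u\in S_\Omega([t_0,\infty))$, and $u$ scatters by Lemma \ref{lem:local}. This proves (2), and shows that $\|u\|_{S_\Omega(\R)}<\infty$.

\subsection{Uniform bounds}
We prove (3) by the profile method of Bahouri and G\'erard \cite{BG}. By Lemma \ref{lem:pers} with $w=0$, and by time reversal, it suffices to bound $\|u\|_{S_\infty([0,\infty))}$. Suppose instead that there are solutions
$$u_n=z_n-\cD_0f(u_n),\qquad\|z_n\|\le M,\qquad\|u_n\|_{S_\infty([0,\infty))}\to\infty.$$

If $g_n$ leaves every compact subset of $\mathcal G$, then $g_nz\rightharpoonup0$ for every free wave $z$. Indeed, $\mathcal G$ acts on the function $F$ in \eqref{plane} by translations and dilations. The usual successive extraction of weak limits in a Hilbert space \cite{BG,TF} therefore gives, along a subsequence,
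$$z_n=\sum_{j=1}^Jg_n^jz^j+z_n^J,$$
with
$$\sum_j\|z^j\|^2\le M^2,\qquad\limsup_n\|z_n^J\|\le M,\qquad\lim_{J\to\infty}\nu(z_n^J)=0.$$
Here $(g_n^j)^{-1}g_n^k$ leaves every compact set when $j\ne k$. By Lemma \ref{lem:inverse},
\begin{equation}\label{rem}
\lim_{J\to\infty}\limsup_{n\to\infty}\|z_n^J\|_{S_\infty(\R)}=0.
\end{equation}

Write
$$g_n^jz(t,x)=(\lambda_n^j)^{\frac2{p-1}}z(\lambda_n^jt+\tau_n^j,\lambda_n^jx).$$
We may assume that $\tau_n^j\to\tau^j\in[-\infty,\infty]$. Let $U^j$ solve $U^j=z^j-\cD_{\tau^j}f(U^j)$. By Lemma \ref{lem:local} and parts (1) and (2), $U^j$ is global and belongs to $S_\Omega(\R)$. For all but finitely many $j$, $\|U^j\|_{S_\Omega(\R)}\lesssim\|z^j\|$. Since $p>2$, it follows that
$$K^p:=\sum_j\|U^j\|_{S_\infty(\R)}^p<\infty.$$
The function $(\cD_{\tau_n^j}-\cD_{\tau^j})f(U^j)$ is a free wave whose norm tends to zero, because $f(U^j)\in N_\Omega(\R)$. Hence
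\begin{equation}\label{prof}
g_n^jU^j=g_n^jz^j-\cD_0f(g_n^jU^j)+o(1)\qquad\text{in }S_\infty(\R).
\end{equation}

Fix $J$ and put $U_n=\sum_{j\le J}g_n^jU^j$. Each $U^j$ can be approximated in $S_\infty$ by its restrictions to compact subsets of the half-plane $\{(t,r):r>0\}$. The images of two such sets under $g_n^j$ and $g_n^k$, with $j\ne k$, are disjoint for large $n$. Therefore
$$\limsup_n\|U_n\|_{S_\infty(\R)}\le K,\qquad\Big\|f(U_n)-\sum_{j\le J}f(g_n^jU^j)\Big\|_{N_\infty(\R)}\to0.$$
Combine this with \eqref{prof} and Proposition \ref{prop:dom}. For $y_n=u_n-U_n$ and every $t>0$, we obtain
$$\|y_n\|_{S_\infty([0,t])}\le\gamma_n+C\big\|(|U_n|^{p-1}+|y_n|^{p-1})y_n\big\|_{N_\infty([0,t])},$$
where $\gamma_n=\|z_n^J\|_{S_\infty(\R)}+o(1)$ does not depend on $t$.

Divide $[0,\infty)$ into $O(1+K^p)$ intervals on each of which $U_n$ is small in $S_\infty$. A continuity argument on successive intervals gives
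$$\|y_n\|_{S_\infty([0,\infty))}\le C(K)\gamma_n,$$
provided that $\gamma_n$ is small in terms of $K$. By \eqref{rem}, this is the case if we take first $J$ and then $n$ large. So $\|u_n\|_{S_\infty([0,\infty))}$ stays bounded along the subsequence, which is a contradiction. Theorem \ref{main} is proved. \qed

\end{document}
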